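\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\fp}{(-\Delta)^s_p}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Unique continuation and the fractional $p$-Laplacian]{Failure of unique continuation for pairs of fractional $p$-harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two solutions of the fractional $p$-Laplace equation in a connected open set can agree on an open subset without agreeing in the whole set. This happens in every dimension, for every $s\in(0,1)$ and for every $p>1$ that is not an even integer. The two solutions belong to $C^\infty_c(\R^d)$ and have no critical points in the domain. They come from a more general fact: every smooth radial or one-dimensional function without critical points becomes an exact solution once its exterior values are suitably chosen.

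The restriction on $p$ is sharp in this class, since for even $p$ we prove that smooth solutions are real analytic away from their critical points. As an application, the values of a function and of its fractional $p$-Laplacian in a ball always determine the function if and only if $p=2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p>1$, $s\in(0,1)$ and $J_p(t):=|t|^{p-2}t$. Up to a normalizing constant, the fractional $p$-Laplacian is
\[
\fp u(x):=P.V.\int_{\R^d}J_p(u(x)-u(x+y))\frac{\dd y}{|y|^{d+sp}},
\]
and the solutions of $\fp u=0$ are called $(s,p)$-harmonic. The corresponding local operator is $\Delta_pu:=\nabla\cdot(|\nabla u|^{p-2}\nabla u)$.

This paper is about the problem of unique continuation:
\begin{quote}
\emph{If two $(s,p)$-harmonic functions in a connected open set $\Omega$ agree on a nonempty open subset, must they agree in $\Omega$?}
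\end{quote}
For $p=2$ the answer is yes. For $p\neq2$ the difference of two solutions need not be a solution, so the question does not reduce to the case in which one of them is zero.

We prove that the answer is no whenever $p$ is not an even integer (see Theorem \ref{thm:main}). In fact, any smooth radial function without critical points can be prescribed in an annulus (see Theorem \ref{thm:exact}). For even $p$ we show that no counterexample of this kind exists (see Theorem \ref{thm:even}). We close with an application to the determination of a function, or of a potential, from Cauchy data.

\subsection{The results and their place in the literature}
For $\Delta_p$ the question above is a classical open problem, listed in Lindqvist's notes \cite{Li19}. In the plane it has a positive answer, by the work of Alessandrini \cite{Al87}, Bojarski and Iwaniec \cite{BI87} and Manfredi \cite{Ma88}. Planar equations with a zeroth order term have recently been treated by Mercuri \cite{Me26}. In any dimension the whole difficulty lies in the critical points, since $p$-harmonic functions are real analytic wherever their gradient is not zero.

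For the fractional Laplacian a much stronger property holds: if $u$ and $(-\Delta)^su$ vanish in the same open set, then $u\equiv0$ in $\R^d$. This goes back to Riesz \cite{Ri38}. It is the basis of the solution of the fractional Calder\'on problem by Ghosh, Salo and Uhlmann \cite{GSU20}, and of its single measurement version \cite{GRSU20}. Strong unique continuation is due to Fall and Felli \cite{FF14} and R\"uland \cite{Ru15}.

For $p\neq2$, the results in the literature that we know are of two types.
\begin{itemize}
\item \emph{One of the two solutions is zero.} Prasad \cite{Pr26} proved that a solution of the parabolic equation which vanishes in an open cylinder vanishes in all of space during the same time interval. Grube \cite{Gr26} obtained a conditional strong-type principle for a range of $s$ and $p$.
\item \emph{The two solutions are ordered in all of $\R^d$.} This is the strong comparison principle, see Jarohs \cite{Ja18} and, for the full range of $s$ and $p$, the recent preprint \cite{SC26}.
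\end{itemize}
To our knowledge, the question for two arbitrary solutions was open for every $p\ne2$. The results just quoted, and the local theory, suggest a positive answer at least in the absence of critical points. We show that even then the answer is positive only for even $p$.

Theorem \ref{thm:exact} should be compared with the theorem of Dipierro, Savin and Valdinoci \cite{DSV17}, by which every smooth function is locally $s$-harmonic up to a small error. For $p=2$ the error cannot be removed, because $s$-harmonic functions are analytic. For $p\notin2\N$ we remove it for radial and one-dimensional functions without critical points.

One step of the proof, Lemma \ref{lem:sing}, draws on the asymptotic expansions of del Teso, Medina and Ochoa \cite{dTMO23}. They split $\fp$ into a singular part and a tail, and they show that the singular part acts as a local $p$-Laplacian multiplied by a weight. We adapt their one-dimensional argument to get this expansion in every $C^k$ norm. Thus the singular part is a smooth function fixed by the interior values, and our task is to find a tail that cancels it exactly. The new point is that this can be done. Moving the level sets of $u$ far from the domain changes the tail, to first order, by a convolution with $|t|^{p-2}$ in the level variable $t=u(x)$. This convolution is an elliptic operator of order $1-p$ precisely when $p$ is not an even integer.

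Two further tools are borrowed. The density statements are proved by duality, as in \cite{DSV17,GSU20}. Smoothness and analyticity are obtained by applying the implicit function theorem to translates of the solution, as in Angenent \cite{An90} and, in localized form, Escher, Pr\"uss and Simonett \cite{EPS03}.

\subsection*{Notation}
We write $B_r(x)$ for the open ball, $B_r:=B_r(0)$ and $2\N:=\{2,4,6,\dots\}$. The spaces $H^m(\R)$ are the $L^2$-based Sobolev spaces, $\hat k(\lambda):=\int k(t)e^{-i\lambda t}\dd t$, and $|D|^{a}$ is the Fourier multiplier with symbol $|\lambda|^a$. The value of the constant $C$ is not always the same.

Let $u\in W^{s,p}_{\rm loc}(\Omega)$ satisfy $\int_{\R^d}|u|^{p-1}(1+|y|)^{-d-sp}\dd y<\infty$. We say that $\fp u=f$ in $\Omega$ if
\begin{equation}\label{eq:weak}
\frac12\iint_{\R^d\times\R^d}J_p(u(x)-u(y))(\zeta(x)-\zeta(y))\frac{\dd x\dd y}{|x-y|^{d+sp}}=\int_\Omega f\zeta\dd x\quad\text{for all }\zeta\in C_c^\infty(\Omega).
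\end{equation}
We call $u$ \emph{noncritical} in $\Omega$ if $u\in C^\infty(\Omega)$ and $\nabla u\neq0$ in $\Omega$. For such functions the principal value converges locally uniformly in $\Omega$ (see \cite[Section 3]{KKL19}). Hence, for continuous $f$, \eqref{eq:weak} is then equivalent to the pointwise equation.

\section{Main results}

In all the statements $d\ge1$ and $s\in(0,1)$ are arbitrary.

\subsection{Failure of unique continuation}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $p\in(1,\infty)\setminus2\N$. Let $\Omega\subset\R^d$ be open and bounded, let $x_0\notin\overline\Omega$, and let $E\subset\R$ be closed. Then there exist $u,v\in C_c^\infty(\R^d)$, both $(s,p)$-harmonic and noncritical in $\Omega$, such that $u\le v$ in $\Omega$ and
\[
\{x\in\Omega:\ u(x)=v(x)\}=\{x\in\Omega:\ |x-x_0|\in E\}.
\]
In particular, $u$ and $v$ can agree on a nonempty open subset of a ball $\Omega$ without agreeing in $\Omega$.
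\end{theorem}

It follows from the next theorem, in which $\ell$ denotes one of the two functions
\[
\ell(x):=x_1\quad\text{(planar case)},\qquad \ell(x):=\log|x|\quad\text{(radial case)}.
\]

\begin{theorem}\label{thm:exact}
Let $p\in(1,\infty)\setminus2\N$ and let $I$ be a compact interval. Let $\phi$ and $f$ be smooth in a neighborhood of $I$, with $\phi>0$ and $\phi'\neq0$ on $I$. Then there exists $w\in C_c^\infty(\R)$ such that $w=\phi$ on $I$ and $u:=w\circ\ell$ satisfies
\[
\fp u=f\circ\ell\quad\text{in}\quad U:=\{x:\ \ell(x)\in\operatorname{int}I\}.
\]
\end{theorem}

\begin{remark}
The condition $\phi>0$ is only a normalization, since constants may be added to $u$. Thus, in dimension one, every smooth function with nonvanishing derivative on $[-1,1]$ is the restriction of a bounded smooth function that is $(s,p)$-harmonic in $(-1,1)$. In any dimension there are noncritical solutions in a ball that are nowhere analytic, and others that are affine in half of the ball but not in all of it. Since $f$ is arbitrary, Theorem \ref{thm:main} also holds for $\fp u=\lambda J_p(u)$, and for $-\Delta_pu+\varepsilon\fp u=0$ with any $\varepsilon>0$.
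\end{remark}

\subsection{Even exponents}
The excluded values of $p$ behave in the opposite way.

\begin{theorem}\label{thm:even}
Let $p\in2\N$. If $u$ is $(s,p)$-harmonic and noncritical in $\Omega$, then $u$ is real analytic in $\Omega$.
\end{theorem}

Theorems \ref{thm:main} and \ref{thm:even}, with the identity theorem for analytic functions, give a complete answer for noncritical solutions.

\begin{corollary}
Let $p>1$ and let $\Omega$ be nonempty, open, bounded and connected. The following are equivalent.
\begin{itemize}
\item[(i)] Any two noncritical $(s,p)$-harmonic functions in $\Omega$ that agree on a nonempty open subset agree in $\Omega$.
\item[(ii)] Every noncritical $(s,p)$-harmonic function in $\Omega$ is real analytic.
\item[(iii)] $p$ is an even integer.
\end{itemize}
\end{corollary}

\begin{remark}
For $p\in\{4,6,\dots\}$ we do not decide whether unique continuation holds for all weak solutions, critical points included. Our construction depends on the exterior values, and it says nothing about the problem for $\Delta_p$.
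\end{remark}

\subsection{Application: Cauchy data and an inverse problem}
The stronger property enjoyed by the fractional Laplacian fails for every other exponent, even or not.

\begin{theorem}\label{thm:cauchy}
Let $p>1$. There exist a ball $W$ and two different functions $u,v\in C_c^\infty(\R^d)$ with
\[
u=v\quad\text{and}\quad\fp u=\fp v\quad\text{in }W
\]
if and only if $p\neq2$.
\end{theorem}

For $p=2$, one exterior measurement with any nonzero datum determines a continuous potential \cite{GRSU20}. For $p>2$ there are data for which this is false.

\begin{corollary}\label{cor:inverse}
Let $p>2$. There exist a bounded open set $\Omega$, a ball $W\subset\R^d\setminus\overline\Omega$, two different potentials $V_1,V_2\in C(\overline\Omega)$ and bounded smooth functions $u_1,u_2\ge1$ such that
\[
\fp u_i+V_iJ_p(u_i)=0\ \text{ in }\Omega,\qquad u_1=u_2\ \text{ in }\R^d\setminus\Omega,\qquad\fp u_1=\fp u_2\ \text{ in }W.
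\]
\end{corollary}

\section{Asymptotic expansion for planar and radial functions}\label{sec:exp}

This section and the next contain the proof of Theorem \ref{thm:exact}. We reduce $\fp$ to an operator $\LL$ on the line and then proceed in four steps.

\smallskip
\noindent\textbf{Step 1.} The singular part of $\LL w$ is a weighted local $p$-Laplacian plus a smooth remainder. Hence $\LL w$ is smooth on $I$ for suitable extensions $w$ of $\phi$.

\noindent\textbf{Step 2.} By adding tall narrow bumps far from $I$, we make $\LL w-f$ as small as we wish in $C^k(I)$.

\noindent\textbf{Step 3.} Take one more bump, of width $\varepsilon$, and move its point at height $\tau$ by $\varepsilon\psi(\tau)$. Up to a positive factor, this changes $\LL w(\xi)$ by approximately
\[
\varepsilon\int|\phi(\xi)-\tau|^{p-2}\psi(\tau)\dd\tau .
\]
We invert this linear operator.

\noindent\textbf{Step 4.} A contraction argument gives a smooth $\psi$ that cancels the error left by Step 2.
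\smallskip

The assumption $p\notin2\N$ is needed only from Step 3 on.

\subsection{Reduction to the line}
Let $\kappa(z):=e^{bz}\kappa_0(z)$ for $z\neq0$. In the planar case we take
\[
b:=0,\qquad\kappa_0(z):=|z|^{-1-sp}\int_{\R^{d-1}}(1+|y'|^2)^{-\frac{d+sp}2}\dd y',\qquad\varpi(x):=1,
\]
where the integral is $1$ if $d=1$. In the radial case we take
\[
b:=\frac{d-sp}2,\qquad\kappa_0(z):=\int_{\partial B_1}(2\cosh z-2\omega_1)^{-\frac{d+sp}2}\dd\sigma(\omega),\qquad\varpi(x):=|x|^{-sp}.
\]
In both cases $\kappa_0$ is even, positive and real analytic in $\R\setminus\{0\}$, and $\kappa$ is integrable in $\{|z|\ge1\}$. Moreover $\kappa_0(z)\le C|z|^{-1-sp}$ for $|z|\le1$. In the radial case this follows from $2\cosh z-2\omega_1\ge z^2+|\omega-e_1|^2$. We define
\[
\LL w(\xi):=\lim_{\varepsilon\to0^+}\int_{|z|>\varepsilon}J_p(w(\xi)-w(\xi+z))\kappa(z)\dd z .
\]

\begin{lemma}\label{lem:red}
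Let $w\in C_c^\infty(\R)$, and assume that the limit defining $\LL w$ is uniform on $I$. Then $u=w\circ\ell$ satisfies $\fp u=\varpi\,(\LL w)\circ\ell$ in $U$.
\end{lemma}

\begin{proof}
Since $u$ is bounded and Lipschitz, the double integral in \eqref{eq:weak} converges absolutely for $\zeta\in C_c^\infty(U)$. We restrict it to the symmetric set $\{|\ell(x)-\ell(y)|>\varepsilon\}$ and let $\varepsilon\to0$. The left-hand side of \eqref{eq:weak} is therefore
\[
\lim_{\varepsilon\to0^+}\int_U\zeta(x)\int_{|\ell(y)-\ell(x)|>\varepsilon}J_p(u(x)-u(y))\frac{\dd y}{|x-y|^{d+sp}}\dd x .
\]
In the planar case we integrate in $y_2,\dots,y_d$. In the radial case we put $y=|x|e^z\omega$, so that $\dd y=|x|^de^{dz}\dd z\dd\sigma(\omega)$ and $|x-y|^2=|x|^2e^z(2\cosh z-2\omega\cdot x/|x|)$. In both cases the inner integral becomes $\varpi(x)\int_{|z|>\varepsilon}J_p(w(\xi)-w(\xi+z))\kappa(z)\dd z$ with $\xi=\ell(x)$.
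\end{proof}

\begin{lemma}\label{lem:dense}
Let $y_*>\max I$ and $k\in\N$. The functions $\xi\mapsto\kappa(y-\xi)$, $y>y_*$, span a dense subspace of $C^k(I)$.
\end{lemma}

\begin{proof}
For large $y$ we have, with convergence in $C^k(I)$,
\[
\kappa(y-\xi)=\sum_{j\ge0}c_j\,\xi^jy^{-1-sp-j}\quad\text{(planar)},\qquad
\kappa(y-\xi)=\sum_{j\ge0}c_j\,e^{(sp+2j)(\xi-y)}\quad\text{(radial)},
\]
where all the $c_j$ are positive. The first formula is the binomial series. For the second, write
\[
\kappa(z)=e^{-spz}\int_{\partial B_1}|e_1-e^{-z}\omega|^{-d-sp}\dd\sigma(\omega).
\]
By Pizzetti's expansion of spherical means, $c_j$ is a positive multiple of $\Delta^j|x|^{-d-sp}$ at $e_1$. This number is positive because $\Delta|x|^{-a}=a(a+2-d)|x|^{-a-2}$.

A continuous functional on $C^k(I)$ that annihilates every $\kappa(y-\cdot)$ must therefore annihilate all the functions $\xi^j$, respectively $e^{(sp+2j)\xi}$. By the Weierstrass theorem it is zero, and the Hahn--Banach theorem gives the result.
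\end{proof}

\subsection{The singular part and the tail}
Fix an even function $\theta\in C_c^\infty((-1,1))$ with $0\le\theta\le1$ and $\theta=1$ near $0$. The singular part of $\LL$ is
\[
S_rw(\xi):=\lim_{\varepsilon\to0^+}\int_{|z|>\varepsilon}J_p(w(\xi)-w(\xi+z))\theta(z/r)\kappa(z)\dd z .
\]
The next lemma is a $C^k$ version of the one-dimensional expansion in \cite{dTMO23}.

\begin{lemma}\label{lem:sing}
Let $w$ be smooth near $I$, with $w'\neq0$ on $I$. For small $r$ the limit above is uniform on $I$ and $S_rw\in C^\infty(I)$. Moreover, for every $k$,
\[
S_rw=-\big(\Delta_pw+2bJ_p(w')\big)\int_0^rz^p\theta(z/r)\kappa_0(z)\dd z+O(r^{2+p(1-s)})\quad\text{in }C^k(I).
\]
\end{lemma}

\begin{proof}
Write $w(\xi+z)-w(\xi)=zQ(\xi,z)$ with $Q(\xi,z):=\int_0^1w'(\xi+\tau z)\dd\tau$. For small $r$ the function $Q$ does not vanish on $I\times[-r,r]$, so $G(\xi,z):=e^{bz}J_p(Q(\xi,z))$ is smooth there. We use $J_p(zQ)=J_p(z)J_p(Q)$ and pair $z$ with $-z$. The truncated integral is then
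\[
-\int_\varepsilon^rz^{p-1}\big(G(\xi,z)-G(\xi,-z)\big)\theta(z/r)\kappa_0(z)\dd z .
\]
By Taylor's formula, $G(\cdot,z)-G(\cdot,-z)=2z\,\partial_zG(\cdot,0)+O(z^3)$ in $C^k(I)$, where
\[
2\partial_zG(\cdot,0)=(p-1)|w'|^{p-2}w''+2bJ_p(w').
\]
Since $z^p\kappa_0(z)\le Cz^{p(1-s)-1}$, the integral converges in $C^k(I)$ as $\varepsilon\to0$, and the expansion follows.
\end{proof}

The tail is not automatically smooth, because $J_p$ may fail to be smooth at the origin. It is smooth at regular values.

\begin{lemma}\label{lem:tail}
Let $g\in C^\infty(\R)$ and let $t_*$ be a regular value of $g$. Let $a(\nu,y)$ be smooth in $y\in\R$ and in a finite-dimensional parameter $\nu$, and vanish for $y$ outside a fixed compact set. Then $\int J_p(t-g(y))a(\nu,y)\dd y$ is a smooth function of $(t,\nu)$ for $t$ near $t_*$.
\end{lemma}

\begin{proof}
By a partition of unity we may assume that $a$ is supported, in $y$, in a compact interval on which either $g\neq t_*$ or $g'\neq0$. In the first case the integrand is smooth for $t$ near $t_*$. In the second case the substitution $\tau=g(y)$ gives
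\[
\int J_p(t-\tau)\tilde a(\nu,\tau)\dd\tau=\int J_p(\tau)\tilde a(\nu,t-\tau)\dd\tau,
\]
where $\tilde a$ is smooth and compactly supported in $\tau$.
\end{proof}

From now on $\phi$ and $f$ are as in Theorem \ref{thm:exact}, and we set
\[
\Lambda:=\phi(I)=[t_0,t_1]\subset(0,\infty),\qquad T:=[t_0/2,2t_1].
\]
We call $w\in C_c^\infty(\R)$ \emph{admissible} if $w=\phi$ near $I$ and every point of $\Lambda$ is a regular value of $w$. Such functions exist. It suffices to extend $\phi$ to a single bump whose only critical values are $0$ and a maximum larger than $t_1$.

\begin{corollary}\label{cor:smooth}
If $w$ is admissible, then $\LL w\in C^\infty(I)$.
\end{corollary}

\begin{proof}
Let $\kappa_r(z):=(1-\theta(z/r))\kappa(z)$, and let $\chi\in C_c^\infty(\R)$ be equal to $1$ on $\supp w$. For $\xi\in I$,
\[
\LL w(\xi)=S_rw(\xi)+J_p(\phi(\xi))\int\kappa_r+\int\big[J_p(\phi(\xi)-w(y))-J_p(\phi(\xi))\big]\chi(y)\kappa_r(y-\xi)\dd y .
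\]
Since $\phi>0$, Lemmas \ref{lem:sing} and \ref{lem:tail} show that each term is smooth.
\end{proof}

\section{Construction of the exterior values}

We now carry out Steps 2--4. Fix a bump $B\in C_c^\infty((0,1))$ which is nondecreasing on $[0,\frac13]$, equal to $3t_1$ on $[\frac13,\frac23]$ and nonincreasing on $[\frac23,1]$, with $B'\neq0$ wherever $0<B<3t_1$. We also fix an integer $k\ge p+1$.

\subsection{Approximate solutions}

\begin{lemma}\label{lem:approx}
Let $w$ be admissible, $y_*>\max\supp w$ and $\eta>0$. There is an admissible $\tilde w$ such that $\tilde w=w$ on $(-\infty,y_*]$ and $\|\LL\tilde w-f\|_{C^k(I)}<\eta$.
\end{lemma}

\begin{proof}
By Corollary \ref{cor:smooth} and Lemma \ref{lem:dense}, there are finitely many distinct points $y_i>y_*$ and numbers $c_i\neq0$ with
\[
\Big\|\LL w+\sum_ic_i\kappa(y_i-\cdot)-f\Big\|_{C^k(I)}<\eta .
\]
Let $e\in C_c^\infty((0,1))$ and let $\delta>0$ be small. Adding $e((\cdot-y_i)/\delta)$ to $w$ changes $\LL w(\xi)$, $\xi\in I$, by
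\[
E_i(\xi):=\delta\int_0^1\big[J_p(\phi(\xi)-e(z))-J_p(\phi(\xi))\big]\kappa(y_i+\delta z-\xi)\dd z .
\]
The effects of bumps with disjoint supports add up. So it suffices to make $E_i$ close to $c_i\kappa(y_i-\cdot)$ in $C^k(I)$, with $\delta$ arbitrarily small and with $e$ having no critical values in $\Lambda$.

Take $0\le\beta\in C_c^\infty((\frac13,\frac23))$ with $\int\beta^{p-1}=1$. Let $M$ be large and $\delta:=|c_i|M^{1-p}$. Suppose that $A\in C^\infty(I)$ is positive. Then
\begin{equation}\label{eq:spike}
\delta\int_0^1\big[J_p(A+M\beta(z))-J_p(A)\big]\kappa(y_i+\delta z-\cdot)\dd z\longrightarrow|c_i|\kappa(y_i-\cdot)\quad\text{in }C^k(I)
\end{equation}
as $M\to\infty$. Indeed, $\delta J_p(A+M\beta)=|c_i|(A/M+\beta)^{p-1}$ tends to $|c_i|\beta^{p-1}$ uniformly. Its $\xi$-derivatives of positive order are $O(\delta M^{\max\{p-2,0\}})=o(1)$, because $A+M\beta\ge\min A>0$.

If $c_i>0$, we take $e:=-M\beta$ and apply \eqref{eq:spike} with $A=\phi$. If $c_i<0$, we take $e:=B+M\beta$. Then $E_i$ equals
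\[
\delta\int_0^1\big[J_p(\phi-B(z))-J_p(\phi)\big]\kappa(y_i+\delta z-\cdot)\dd z
\]
minus the left-hand side of \eqref{eq:spike} with $A=3t_1-\phi$. By Lemma \ref{lem:tail}, with parameter $(\xi,\delta)$, the displayed term is $O(\delta)$ in $C^k(I)$. In both cases $E_i\to c_i\kappa(y_i-\cdot)$, and $e$ has no critical values in $\Lambda$.
\end{proof}

\subsection{The linear problem in the level variable}
Let $\HH:=H^{p+1}(\R)$. For compactly supported $\psi$ define
\[
\JJ\psi(t):=(J_p'*\psi)(t)=(p-1)\int|t-\tau|^{p-2}\psi(\tau)\dd\tau .
\]
Away from the origin, the Fourier transform of $J_p'$ is $\gamma_p|\lambda|^{1-p}$, where
\[
\gamma_p:=2\,\Gamma(p)\sin\frac{\pi p}2 .
\]
This constant vanishes exactly when $p\in2\N$.

Given $\rho>0$, split $J_p'=k_0+k_1$ with $k_0:=\theta(\cdot/\rho)J_p'\in L^1(\R)$. The function $k_1$ is smooth, and its derivatives of order greater than $p-1$ are integrable. Hence $\hat k_0$ is bounded and
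\begin{equation}\label{eq:symbol}
\hat k_0(\lambda)=\gamma_p|\lambda|^{1-p}+O(|\lambda|^{-N})\quad\text{as }|\lambda|\to\infty,\quad\text{for every }N.
\end{equation}
In particular, if $a$ and $\psi$ are supported in a fixed compact set, then
\begin{equation}\label{eq:bdd}
\|a\,\JJ\psi\|_{\HH}\le C\|a\|_{C^k}\|\psi\|_{H^2}.
\end{equation}

\begin{lemma}\label{lem:linear}
Let $p\notin2\N$. There exist $\chi,\psi_1,\dots,\psi_N\in C_c^\infty(\operatorname{int}T)$, bounded linear functionals $l_1,\dots,l_N$ on $\HH$, and a linear operator $K$ on $\HH$ with $\|K\|\le\frac14$ and $K(\HH)\subset C_c^\infty(\R)$, such that the bounded operators $R_0,R:\HH\to H^2(\R)$ given by
\[
R_0g:=\gamma_p^{-1}\chi\,|D|^{p-1}g,\qquad Rg:=R_0g-\sum_{i=1}^Nl_i(g)\psi_i
\]
satisfy $\JJ Rg=g+Kg$ on $\Lambda$, for all $g\in\HH$.
\end{lemma}

\begin{proof}
Choose $\chi_1,\chi\in C_c^\infty(\operatorname{int}T)$ and $\rho>0$ so that $\chi_1=1$ near $\Lambda$ and $\chi=1$ on $\supp\chi_1+[-\rho,\rho]$. Then $\chi_1\JJ R_0g=\chi_1g+K_0g$, where
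\[
K_0g:=\chi_1\big(\gamma_p^{-1}k_0*|D|^{p-1}g-g\big)+\chi_1\,(k_1*R_0g).
\]
By \eqref{eq:symbol} and the smoothness of $k_1$, the operator $K_0$ maps $\HH$ boundedly into every $H^m(\R)$, and its values are supported in $\supp\chi_1$. Hence it is compact on $\HH$.

We claim that the subspace
\[
\mathcal V:=\{g\in C_c^\infty(\R):\ g=\JJ\psi\text{ on }\Lambda\text{ for some }\psi\in C_c^\infty(\operatorname{int}T)\}
\]
is dense in $\HH$. Let $\mu\in H^{-p-1}(\R)$ annihilate $\mathcal V$. Since $C_c^\infty(\R\setminus\Lambda)\subset\mathcal V$, we have $\supp\mu\subset\Lambda$. Testing with $\chi_1\JJ\psi$ gives $J_p'*\mu=0$ in $\operatorname{int}T$.

If $p$ is an odd integer, the derivative of order $p-1$ of $J_p'$ is a nonzero multiple of the Dirac mass, and so $\mu=0$. If $p$ is not an integer, the analytic function $\tau\mapsto\langle\mu,(\tau-\cdot)^{p-2}\rangle$ vanishes in $(t_1,2t_1)$, and hence in $(t_1,\infty)$. We expand it at infinity. None of the coefficients $\binom{p-2}{j}$ is zero, so all the moments of $\mu$ vanish, and again $\mu=0$. This proves the claim.

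Since $K_0$ is compact and $\mathcal V$ is dense, there is a finite rank operator $K_1g=\sum_il_i(g)g_i$ with $g_i\in\mathcal V$ and $\|K_0-K_1\|\le\frac14$. We choose $\psi_i$ with $\JJ\psi_i=g_i$ on $\Lambda$, and we set $K:=K_0-K_1$.
\end{proof}

\subsection{The nonlinear problem}
Fix an admissible $w_0$ and a point $y_0>\max\supp w_0$. The kernel $\kappa$ is positive and analytic near $y_0-I$. We expand it, use $t=\phi(\xi)$ as variable, and multiply the coefficients by a fixed cutoff equal to $1$ on $\Lambda$. This gives $A_0\ge1$ and functions $b_n\in C_c^\infty(\R)$, supported in a common compact set, such that
\begin{equation}\label{eq:series}
\frac{\kappa(y_0+z-\xi)}{\kappa(y_0-\xi)}=1+\sum_{n\ge1}b_n(\phi(\xi))z^n\quad\text{for }\xi\in I,\ |z|<A_0^{-1}.
\end{equation}
By the Cauchy estimates we may assume that $\|b_n\|_{C^j}\le C_jA_0^n$ for all $j$ and $n$, with $A_0$ independent of $j$.

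Let $Z\in C_c^\infty(\R)$ agree on $T$ with the inverse of the increasing branch of $B$. Thus $Z(T)\subset(0,\frac13)$ and $Z'>0$ on $T$. Define
\[
\NN_\varepsilon(\psi):=\sum_{n\ge1}\frac{\varepsilon^n}{n+1}\,b_n\,\JJ\big[(Z+\psi)^{n+1}-Z^{n+1}\big].
\]

\begin{lemma}\label{lem:nonlinear}
Let $p\notin2\N$. There exist $\varepsilon\in(0,A_0^{-1})$ and $\delta_0>0$ with the following property. For every $h\in C_c^\infty(\R)$ with $\|h\|_{\HH}\le\delta_0$ there is $\psi\in C_c^\infty(\operatorname{int}T)$ such that $|\psi'|<Z'$ on $T$ and
\[
\JJ\psi+\NN_\varepsilon(\psi)=h\quad\text{on }\Lambda.
\]
\end{lemma}

\begin{proof}
\emph{Existence.} The space $H^2(\R)$ is an algebra, say with constant $C_0\ge1$. Put $C_*:=A_0C_0(\|Z\|_{H^2}+1)$ and assume $C_*\varepsilon\le\frac12$. By \eqref{eq:bdd}, $\NN_\varepsilon$ is a smooth map from $\{\psi:\ \supp\psi\subset T,\ \|\psi\|_{H^2}<1\}$ to $\HH$. It satisfies $\NN_\varepsilon(0)=0$ and
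\[
D\NN_\varepsilon(\psi)\dot\psi=\sum_{n\ge1}\varepsilon^nb_n\JJ\big[(Z+\psi)^n\dot\psi\big],\qquad\|D\NN_\varepsilon(\psi)\|\le C\varepsilon .
\]
Fix $\varepsilon$ so small that $C\varepsilon\max\{\|R\|,\|R_0\|\}\le\frac14$. Then fix $\delta_0$ so small that $\|g\|_{\HH}\le2\delta_0$ implies $\|Rg\|_{H^2}<1$ and $|(Rg)'|<Z'$ on $T$. The map
\[
g\mapsto h-Kg-\NN_\varepsilon(Rg)
\]
has Lipschitz constant at most $\frac12$ on the closed ball of radius $2\delta_0$ in $\HH$, and it maps this ball into itself. Let $g$ be its fixed point. By Lemma \ref{lem:linear}, $\psi:=Rg$ solves the equation on $\Lambda$.

\emph{Smoothness.} The functions $h_*:=h-Kg$ and $\psi_*:=\sum_il_i(g)\psi_i$ belong to $C_c^\infty(\R)$, and we now regard them as fixed. Write $F^a:=F(\cdot+a)$ for the translates of a function $F$. For $(a,\tilde g)$ near $(0,g)$ in $\R\times\HH$, let $\tilde\psi:=\gamma_p^{-1}\chi^a|D|^{p-1}\tilde g-\psi_*^a$ and
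\[
\Theta(a,\tilde g):=\tilde g-h_*^a+\sum_{n\ge1}\frac{\varepsilon^n}{n+1}\,b_n^a\,\JJ\big[(Z^a+\tilde\psi)^{n+1}-(Z^a)^{n+1}\big].
\]
Only functions in $C_c^\infty(\R)$ are translated here, so each term is a smooth map into $\HH$. Near $(0,g)$ we have $\|\tilde\psi\|_{H^2}<1$. Hence the derivatives of order $j$ of the $n$-th term are bounded by $C_j(n+1)^j(C_*\varepsilon)^n$, and $\Theta$ is smooth. The derivative $\partial_{\tilde g}\Theta(0,g)=\mathrm{Id}+D\NN_\varepsilon(\psi)R_0$ is invertible.

The operators $\JJ$ and $|D|^{p-1}$ commute with translations, so $\Theta(a,g^a)=0$. Also $g^a\to g$ in $\HH$ as $a\to0$. By the implicit function theorem, $a\mapsto g^a$ is a smooth map into $\HH$ near $a=0$. Thus all the derivatives of $g$ belong to $\HH$, and $\psi=Rg\in C_c^\infty(\operatorname{int}T)$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:exact} and Theorem \ref{thm:main}}

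\begin{proof}[Proof of Theorem \ref{thm:exact}]
In the radial case we replace $f(\xi)$ by $e^{sp\xi}f(\xi)$. By Lemmas \ref{lem:red} and \ref{lem:sing}, it then suffices to find $w\in C_c^\infty(\R)$ with $w=\phi$ near $I$ and $\LL w=f$ on $I$.

Let $\varepsilon$ and $\delta_0$ be given by Lemma \ref{lem:nonlinear}. The function $w_1:=w_0+B((\cdot-y_0)/\varepsilon)$ is admissible. We apply Lemma \ref{lem:approx} to $w_1$, with $y_*=y_0+1$ and with $\eta$ to be chosen, and we call the resulting function $w_2$. Define $h\in C^\infty(\Lambda)$ by
\[
h(\phi(\xi)):=\frac{f(\xi)-\LL w_2(\xi)}{\varepsilon\,\kappa(y_0-\xi)},\qquad\xi\in I.
\]
By Seeley's extension theorem \cite{Se64}, $h$ extends to a function in $C_c^\infty(\R)$ with $\|h\|_{\HH}\le C\|h\|_{C^k(\Lambda)}\le C\eta/\varepsilon$. The numbers $\varepsilon$, $\delta_0$ and $C$ do not depend on $w_2$. So we may choose $\eta$ such that $\|h\|_{\HH}\le\delta_0$. Let $\psi$ be given by Lemma \ref{lem:nonlinear}.

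The map $Z+\psi$ is an increasing diffeomorphism of $T$ onto $Z(T)$, and it equals $Z$ near the endpoints of $T$. Let $B_\psi:=(Z+\psi)^{-1}$ on $Z(T)$ and $B_\psi:=B$ elsewhere. Then $B_\psi\in C_c^\infty((0,1))$. For $\tau\in T$, the interval $\{B_\psi>\tau\}$ is obtained from $\{B>\tau\}$ by moving its left endpoint from $Z(\tau)$ to $Z(\tau)+\psi(\tau)$. The other superlevel sets do not change. We set
\[
w:=w_2+(B_\psi-B)\Big(\frac{\cdot-y_0}{\varepsilon}\Big)\in C_c^\infty(\R).
\]

Let $\xi\in I$ and $t=\phi(\xi)$. For $c\ge0$ we have $J_p(t-c)=J_p(t)-\int_0^cJ_p'(t-\tau)\dd\tau$. By this identity, Fubini's theorem and \eqref{eq:series},
\begin{align*}
\LL w(\xi)-\LL w_2(\xi)&=\varepsilon\int_0^1\big[J_p(t-B_\psi(z))-J_p(t-B(z))\big]\kappa(y_0+\varepsilon z-\xi)\dd z\\
&=\varepsilon\int_TJ_p'(t-\tau)\int_{Z(\tau)}^{Z(\tau)+\psi(\tau)}\kappa(y_0+\varepsilon z-\xi)\dd z\dd\tau\\
&=\varepsilon\,\kappa(y_0-\xi)\big(\JJ\psi+\NN_\varepsilon(\psi)\big)(t).
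\end{align*}
The last expression is $\varepsilon\kappa(y_0-\xi)h(t)=f(\xi)-\LL w_2(\xi)$. Hence $\LL w=f$ on $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $x_0=0$. Choose $I$ so that $\log|x|\in\operatorname{int}I$ for all $x\in\overline\Omega$. Let $\vartheta\in C^\infty(\R)$ be nonnegative with zero set $E$. After multiplying it by a small constant, we have $|\vartheta'(e^\xi)|<1$ for $\xi\in I$. We apply the radial case of Theorem \ref{thm:exact}, with $f=0$, to $\phi(\xi)=e^\xi$ and to $\phi(\xi)=e^\xi+\vartheta(e^\xi)$. This gives $u,v\in C_c^\infty(\R^d\setminus\{0\})$ that are $(s,p)$-harmonic in $\Omega$ and satisfy
\[
u(x)=|x|,\qquad v(x)=|x|+\vartheta(|x|)\qquad\text{for }x\in\Omega.\qedhere
\]
\end{proof}

\section{Analyticity in the case $p\in2\N$}

Here we prove Theorem \ref{thm:even}. Now $J_p(t)=t^{p-1}$, so the tail is a polynomial in $u(x)$ and the mechanism of the previous section disappears.

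It suffices to prove analyticity near one point. After a translation and a dilation we may assume that this point is $0$, that $\overline{B_{55}}\subset\Omega$, and that $|\nabla u-\nabla u(0)|\le\frac14|\nabla u(0)|$ in $B_{55}$. Let $e:=\nabla u(0)/|\nabla u(0)|$ and $\mathcal C:=\{z:\ z\cdot e>|z|/2\}$. Then
\begin{equation}\label{eq:cone}
u(x+z)-u(x)\ge\tfrac14|\nabla u(0)||z|\quad\text{if }x,\,x+z\in B_{55}\text{ and }z\in\mathcal C.
\end{equation}
In this section we write $\delta w:=w(x)-w(y)$, $\nu:=d+sp+2-p$ and $m:=d+3$. Let $V$ and $X$ be the Hilbert spaces obtained by completing $C_c^\infty(B_1)$ in the norms
\[
\|w\|_V^2:=\|w\|_{L^2}^2+\iint_{|x-y|<6}\frac{|\delta w|^2}{|x-y|^{\nu}}\dd x\dd y,\qquad\|w\|_X^2:=\sum_{|\alpha|\le m}\|\partial^\alpha w\|_V^2 .
\]
These norms are finite because $\nu<d+2$. The linearization of the equation at $u$ is a multiple of the form
\[
\mathcal B(w,\zeta):=\iint(\delta u)^{p-2}\,\delta w\,\delta\zeta\,\frac{\dd x\dd y}{|x-y|^{d+sp}} .
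\]

\begin{lemma}\label{lem:coercive}
There is $c>0$ such that $\mathcal B(w,w)\ge c\|w\|_V^2$ for all $w\in C_c^\infty(B_1)$.
\end{lemma}

\begin{proof}
Let $G(z):=\|w(\cdot+z)-w\|_{L^2}^2$. The integrand of $\mathcal B(w,w)$ is nonnegative, so \eqref{eq:cone} gives
\[
\mathcal B(w,w)\ge c\int_{\mathcal C\cap B_{54}}G(z)|z|^{-\nu}\dd z .
\]
Since $G(z)=2\|w\|_{L^2}^2$ for $|z|>2$, the right-hand side controls $\|w\|_{L^2}^2$.

Now let $0<|z|<6$. We average the inequality $G(z)\le2G(z')+2G(z'+z)$ over $z'\in B_{|z|}(7|z|e)$ and obtain
\[
G(z)\le C|z|^{-d}\int_{B_{2|z|}(7|z|e)}G(z')\dd z'.
\]
The last ball is contained in $\mathcal C\cap\{5|z|<|z'|<9|z|\}$. Multiplying by $|z|^{-\nu}$ and using Fubini's theorem, we get $\int_{B_6}G|z|^{-\nu}\dd z\le C\int_{\mathcal C\cap B_{54}}G|z|^{-\nu}\dd z$.
\end{proof}

Fix $\eta\in C_c^\infty(B_1)$ with $\eta(0)=1$. For small $a\in\R^d$, the map $\Phi_a(x):=x+\eta(x)a$ is a diffeomorphism of $\R^d$ that preserves $B_1$. For $w,\zeta\in C_c^\infty(B_1)$ define
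\[
\mathcal F(a,w)[\zeta]:=\iint(\delta u+\delta w)^{p-1}\,\delta\zeta\;K_a(x,y)\dd x\dd y,\qquad
K_a(x,y):=\frac{(1+a\cdot\nabla\eta(x))(1+a\cdot\nabla\eta(y))}{|\Phi_a(x)-\Phi_a(y)|^{d+sp}}.
\]
We use $\zeta\circ\Phi_a^{-1}$ as test function in \eqref{eq:weak} and change variables. This gives
\begin{equation}\label{eq:wa}
\mathcal F(a,w_a)=0,\qquad\text{where }w_a:=u\circ\Phi_a-u\in C_c^\infty(B_1).
\end{equation}
Let $Y$ be the product of copies of $V^*$ indexed by $|\alpha|\le m$, and let $F(a,w)$ be the family of functionals $\zeta\mapsto\mathcal F(a,w)[\partial^\alpha\zeta]$, $|\alpha|\le m$.

\begin{lemma}\label{lem:analytic}
The map $F$ extends to a real analytic map from a neighborhood of $(0,0)$ in $\R^d\times X$ to $Y$. Its derivative $\mathcal A:=\partial_wF(0,0)$ satisfies $\|w\|_X\le C\|\mathcal Aw\|_Y$.
\end{lemma}

\begin{proof}
Let $Q:=\delta\eta/|x-y|$ and $\omega:=(x-y)/|x-y|$. Then
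\[
|\Phi_a(x)-\Phi_a(y)|^2=|x-y|^2\big(1+2(a\cdot\omega)Q+(a\cdot a)Q^2\big).
\]
The operator $\partial_x+\partial_y$ annihilates functions of $x-y$, and all the functions $(\partial_x+\partial_y)^\alpha Q$ are bounded. Hence $K_a$ extends holomorphically to $a\in\mathbb C^d$, $|a|<a_0$, with
\begin{equation}\label{eq:Ka}
|(\partial_x+\partial_y)^\alpha K_a(x,y)|\le C|x-y|^{-d-sp}\quad\text{for }|\alpha|\le m.
\end{equation}
Take $\chi\in C_c^\infty(B_3)$ with $\chi=1$ on $B_2$, and split $K_a=\chi(x)\chi(y)K_a+(1-\chi(x)\chi(y))K_a$.

\emph{The tail.} The second piece contributes to $\mathcal F(a,w)[\zeta]$ the quantity
\[
2\int_{B_1}\zeta(x)\int\big(u(x)+w(x)-u(y)\big)^{p-1}(1-\chi(y))K_a(x,y)\dd y\dd x=\sum_{j=0}^{p-1}\int_{B_1}c_j(a,x)\,w^j\zeta\dd x .
\]
The coefficients $c_j$ are holomorphic in $a$ and uniformly bounded in $C^m(\overline{B_1})$. We replace $\zeta$ by $\partial^\alpha\zeta$ and integrate by parts. Since $H^m(\R^d)$ is an algebra, the term of degree $j$ is bounded by $C\|w\|_X^j\|\zeta\|_{L^2}$.

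\emph{The singular part.} In the contribution of the first piece to $\mathcal F(a,w)[\partial^\alpha\zeta]$, we put $y=x+z$ and integrate by parts in $x$ for fixed $z$. We obtain a finite linear combination of terms
\begin{equation}\label{eq:terms}
\iint_{B_3\times B_3}\prod_{i=1}^{p-1}\delta(\partial^{\alpha_i}f_i)\;\delta\zeta\;(\partial_x+\partial_y)^{\alpha_0}\big(\chi(x)\chi(y)K_a\big)\dd x\dd y,\qquad f_i\in\{u,w\},\quad\sum_{i=0}^{p-1}\alpha_i=\alpha .
\end{equation}
A factor with $f_i=u$ is bounded by $C|x-y|$. A factor with $f_i=w$ and $|\alpha_i|\le m/2$ is bounded by $C\|w\|_X|x-y|$, by the Sobolev embedding and because $m>d+2$. At most one factor is of neither type. We use these bounds for $p-2$ factors. Together with \eqref{eq:Ka}, they produce the weight $|x-y|^{-\nu}$. To the remaining factor and $\delta\zeta$ we apply the Cauchy--Schwarz inequality with this weight. Thus a term of degree $j$ in $w$ is bounded by $C\|w\|_X^j\|\zeta\|_V$.

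The same estimates hold when the $j$ copies of $w$ are different functions. Hence
\[
F(a,w)=\sum_{j=0}^{p-1}F_j(a)(w,\dots,w),
\]
where the $j$-linear maps $F_j(a):X^j\to Y$ are bounded uniformly for complex $|a|<a_0$. Their values on smooth arguments and smooth test functions are holomorphic in $a$. By the Cauchy estimates, each $F_j$ is a power series in $a$ that converges in operator norm near $0$. So $F$ is analytic.

\emph{The lower bound.} We have $(\mathcal Aw)_\alpha[\zeta]=(p-1)\mathcal B(w,\partial^\alpha\zeta)$. In the terms above with $a=0$ and $j=1$, we set apart those in which all the derivatives fall on $w$. Estimating the others as before, we find
\[
\big|\mathcal B(w,\partial^\alpha\zeta)-(-1)^{|\alpha|}\mathcal B(\partial^\alpha w,\zeta)\big|\le C\|\zeta\|_V\sum_{|\alpha'|<|\alpha|}\|\partial^{\alpha'}w\|_V .
\]
Taking $\zeta=\partial^\alpha w$ and using Lemma \ref{lem:coercive} gives
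\[
\|\partial^\alpha w\|_V\le C\|\mathcal Aw\|_Y+C\sum_{|\alpha'|<|\alpha|}\|\partial^{\alpha'}w\|_V .
\]
Induction on $|\alpha|$ and density complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:even}]
Since $X$ and $Y$ are Hilbert spaces, Lemma \ref{lem:analytic} shows that $\mathcal A$ has a bounded left inverse $P$. The analytic map $PF$ vanishes at $(0,0)$, and its $w$-derivative there is the identity. By the analytic implicit function theorem, its zeros near $(0,0)$ form the graph of an analytic map $a\mapsto w(a)\in X$. Since $u$ is smooth, $w_a\to0$ in $X$ as $a\to0$. Thus \eqref{eq:wa} gives $w_a=w(a)$ for small $a$. Evaluation at the origin is a bounded functional on $X$, and therefore
\[
u(a)=u(\Phi_a(0))=u(0)+w_a(0)
\]
is an analytic function of $a$ near $0$.
\end{proof}

\section{Application to Cauchy data}

It remains to prove Theorem \ref{thm:cauchy} and Corollary \ref{cor:inverse}. Let $p\ge2$ and let $u$ differ from a constant by a function in $C_c^\infty(\R^d)$. Then
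\[
|J_p(u(x)-u(x+y))+J_p(u(x)-u(x-y))|\le C\min\{|y|^p,1\},
\]
so $\fp u$ is defined at every point and is continuous.

\begin{proof}[Proof of Theorem \ref{thm:cauchy}]
For $p=2$ no such pair exists. Indeed, by \cite[Theorem 1.2]{GSU20}, a function in $C_c^\infty(\R^d)$ that vanishes in a ball together with its fractional Laplacian is identically zero. For $p\notin2\N$ the pair is given by Theorem \ref{thm:main}.

Let $p\ge4$ be even. Take a nonzero odd function $g\in C_c^\infty(\R^d\setminus\overline{B_2})$, and for $(x,t)\in B_1\times\R$ define
\[
G(x,t):=\int_{\supp g}\big[(t-g(y))^{p-1}-t^{p-1}\big]\frac{\dd y}{|x-y|^{d+sp}} .
\]
This function is smooth. Since $g$ is odd, $G(0,0)=0$. Since $p\ge4$,
\[
\partial_tG(0,0)=(p-1)\int g(y)^{p-2}\frac{\dd y}{|y|^{d+sp}}>0 .
\]
By the implicit function theorem there are $u\in C_c^\infty(B_1)$ and a ball $W\subset B_1$ centered at $0$ such that $G(x,u(x))=0$ in $W$. Let $v:=u+g$. Then $v=u$ in $W$, and $\fp v(x)-\fp u(x)=G(x,u(x))=0$ for $x\in W$.
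\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inverse}]
Take the two functions of Theorem \ref{thm:cauchy}, and translate them so that the ball there is $B_{2r}$. Adding the same constant to both, we obtain $u_1,u_2\ge1$. Let $W:=B_r$ and $\Omega:=B_R\setminus\overline{B_{2r}}$, with $R$ so large that $u_1=u_2$ outside $\Omega$. Set $V_i:=-u_i^{1-p}\fp u_i$. We only have to check that $V_1\neq V_2$.

After exchanging the indices if necessary, $\lambda:=\max(u_1/u_2)>1$, and the maximum is attained at some $x_*\in\Omega$. Then
\[
u_1(x_*)-u_1(y)\ge\lambda\big(u_2(x_*)-u_2(y)\big)\quad\text{for all }y\in\R^d,
\]
with strict inequality outside $\Omega$. Hence $\fp u_1(x_*)>\lambda^{p-1}\fp u_2(x_*)$, which means that $V_1(x_*)<V_2(x_*)$.
\end{proof}

\end{document}
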